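\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bI}{{\bf I}}
\newcommand{\dfc}{\operatorname{def}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Ballistic deposition on the line:\\ Stationary distributions and convergence to equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ballistic deposition on $\Z$. Unit blocks fall on each site at Poisson times, and stick either to the top of that site's column or to the side of a taller neighbor. The state is the sequence of height differences between adjacent columns. Chatterjee proved that a stationary distribution exists, and conjectured that it is not unique. We prove this conjecture in dimension one, as part of the following results. (a) There is $p_c\in(0,\infty]$ such that the translation-invariant stationary distributions with integrable height differences are mixtures of ergodic distributions $\nu_p$, one for each slope $|p|\le p_c$. Each $\nu_p$ attracts every ergodic initial distribution of slope $p$. In particular, the initially flat surface converges to an equilibrium. (b) The growth speed is a strictly convex function of the slope on $[-p_c,p_c]$. (c) Near slope zero, the growth speed increases strictly more slowly than the slope. Results (b) and (c) are the main steps toward (a); (b) also gives differentiability of the limit shape function.
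\end{abstract}

\section{Introduction}

In ballistic deposition, unit blocks fall on the sites of $\Z$ according to independent Poisson processes. A block stops as soon as it touches the column below it or the side of a neighboring column. This is a standard model of surface growth. It is believed to be in the KPZ universality class, but no exact solution or explicit stationary distribution is known. Heights grow without bound, so the natural state is the surface re-centered at one column. We ask which stationary distributions this state has, and whether the process converges to them.

Two lines of earlier work are relevant. The first concerns the heights. Sepp\"al\"ainen \cite{Sep} proved a hydrodynamic limit, Penrose \cite{Pen} studied growth and roughness, and Sudijono \cite{Sud} recently proved a linear bound on the variance. The second concerns the re-centered surface. Chatterjee \cite{Cha} showed, in every dimension, that a stationary distribution exists, and he conjectured that there is more than one. The conjecture is recalled in \cite{Sud}. To our knowledge, convergence of the re-centered surface was also unknown, even from the flat initial state.

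There is a familiar obstacle. One can start from a surface of slope $p$ and take a limit of time averages. But the limit might be a mixture of other slopes, or part of the slope might escape into ever higher and rarer cliffs. Because of the first possibility, results for related models without explicit equilibria give stationary distributions only for an unspecified closed set of parameters \cite{MP,BGRS}. In last-passage percolation this issue is tied to the long-standing question of differentiability of the limit shape \cite{GRS}.

We prove the following.
\begin{description}
\item[(a)] Theorem~\ref{th-main} describes all translation-invariant stationary distributions with integrable height differences, and proves convergence to them. Their slopes fill a non-degenerate interval. This settles Chatterjee's conjecture in dimension one.
\item[(b)] Theorem~\ref{th-convex} shows that the growth speed is not affine between the slopes of two stationary distributions. This excludes mixtures of slopes.
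\item[(c)] Theorem~\ref{th-pc} shows that the speed has derivative less than $1$ near slope zero. This excludes the escape of small slopes into cliffs.
\end{description}

The plan for (a) comes from Stolyar's paper \cite{St} on a mean-field particle system. There, a drift bound gives tightness of the re-centered states, and every limit point is stationary. An $L_1$ contraction then identifies the limit, since it cannot be strict between two stationary copies. We use the same three steps, with the contraction in the form of Liggett's coupling argument \cite{Lig} and the drift bound essentially that of \cite{Cha}. In \cite{St} the drift bound gives a moment of order greater than one, and the mean-field speed does not depend on the state. Neither is available here, and (b) and (c) take their place.

Our concentration estimate uses a martingale of Aldous \cite{Ald}, applied to ballistic deposition in \cite{Sud}, and approximate superadditivity in the spirit of \cite{Ale}. The last step of (c) is a perturbation argument of the kind used in \cite{NP}. Differentiability of shape functions is known for some continuous-space models \cite{BD}, by a shear argument that has no analog here. We also recall a recent announcement of differentiability for planar first-passage percolation with exponential weights. We have not consulted or used that work, and Section~\ref{sec-convex} may overlap with it in method.

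\subsection{Outline of the rest of the paper.}

Section~\ref{sec-model} defines the model, Section~\ref{sec-notation} fixes notation, and Section~\ref{sec-results} states the results. Section~\ref{sec-speed} treats the growth speed. Theorem~\ref{th-convex} is proved in Section~\ref{sec-convex}, and is used in Section~\ref{sec-exist} to construct stationary distributions. Theorems~\ref{th-pc} and \ref{th-main} are proved in Sections~\ref{sec-pc} and \ref{sec-main}. Section~\ref{sec-discuss} lists what remains open.

\section{The model and main results.}
\label{sec-model}

The height of column $x\in\Z$ at time $t\ge0$ is $h(t,x)\in\Z$. Each site has an independent Poisson clock of rate $1$. When the clock at $x$ rings, $h(x)$ is replaced by
\begin{equation}\label{eq-rule}
\max\{h(x-1),\ h(x)+1,\ h(x+1)\}.
\end{equation}
The state is $\eta=(\eta_x)\in\Z^\Z$, where $\eta_x=h(x+1)-h(x)$. It carries the same information as $h(\cdot)-h(0)$. A ring at $x$ raises $h(x)$ by
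$$
J_x=\max\{1,\eta_x,-\eta_{x-1}\},
$$
so $\eta(\cdot)$ is a Markov process.

A surface of slope $p$ grows at a speed $v(p)$. The function $v$ is even, convex and $1$-Lipschitz. Let $p_c$ be the first non-negative slope at which its right derivative equals $1$.

\smallskip\noindent{\bf Informal statement of Theorem~\ref{th-main}.} {\em There is one equilibrium for each slope $|p|\le p_c$, and none for larger slopes. A surface of slope $p$ converges to the equilibrium of that slope.}

\smallskip\noindent{\bf Informal statement of Theorem~\ref{th-convex}.} {\em The speed is not affine between two equilibrium slopes.}

\smallskip\noindent{\bf Informal statement of Theorem~\ref{th-pc}.} {\em The critical slope $p_c$ is positive.}

\section{Basic notation}
\label{sec-notation}

We write $C$ for a finite constant that may change from line to line. It may depend on the slopes under consideration, but not on large parameters. An event depending on a large parameter $n$ holds {\em with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$. Throughout, $\alpha=0.51$.

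A {\em path} on $[s,t]$ is a right-continuous step function $\gamma:[s,t]\to\Z$ that jumps only to neighboring sites, and jumps to $y$ only at a ring of the clock at $y$. Its {\em displacement} is $\Delta(\gamma)=\gamma(t)-\gamma(s)$. Its {\em score} $w(\gamma)$ is the number of $r\in(s,t]$ such that $\gamma(r-)=\gamma(r)$ and the clock at $\gamma(r)$ rings at time $r$. Both add up under concatenation. Staying at one site is always allowed. By \eqref{eq-rule},
\begin{equation}\label{eq-paths}
h(t,x)=\max\{h(s,\gamma(s))+w(\gamma):\ \gamma \mbox{ a path on $[s,t]$},\ \gamma(t)=x\}.
\end{equation}
For $p\in\R$, put
$$
G_p(t)=\max\{w(\gamma)-p\Delta(\gamma):\ \gamma \mbox{ a path on $[0,t]$},\ \gamma(0)=0\}.
$$

A distribution of $\eta$ {\em has slope $p$} if it is translation invariant, $\E|\eta_0|<\infty$, and $h(x)/x\to p$ a.s. as $|x|\to\infty$. Every translation-ergodic distribution with $\E\eta_0=p$ has slope $p$, and the flat surface has slope $0$. For a distribution of slope $p$,
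\begin{equation}\label{eq-osc}
O(n)=\max_{|x|\le n}|h(x)-h(0)-px| \quad\mbox{satisfies}\quad \E O(n)=o(n).
\end{equation}
Indeed, $O(n)/n\to0$ a.s., and $O(n)/n$ is dominated by the uniformly integrable averages $n^{-1}\sum_{|x|\le n}(|\eta_x|+|p|)$. Initial states are always independent of the clocks.

We use two standard tools. The first is Freedman's inequality \cite{Fre}, in continuous time. If a martingale $M$ has jumps bounded by $1$ and predictable quadratic variation $\langle M\rangle_t\le t$, then
$$\pr\{|M_t-M_0|\ge y\}\le2\exp(-y^2/(2(t+y))).$$
The second is a form of Mecke's formula \cite[Theorem 4.1]{LP}. If $\omega$ is a unit-rate Poisson process on a set $\Lambda$ of finite measure $|\Lambda|$, and $F$ is bounded, then
\begin{equation}\label{eq-mecke}
\E\big[F(\omega)(\omega(\Lambda)-|\Lambda|)\big]=\int_\Lambda\E\big[F(\omega+\delta_u)-F(\omega)\big]\,du.
\end{equation}

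\section{Formal statements of main results}
\label{sec-results}

Lemma~\ref{lem-conc} below shows that the {\em speed} $v(p)=\lim_{t\to\infty}\E G_p(t)/t$ exists, and is even, convex and $1$-Lipschitz. Define
$$
p_c=\inf\{p\ge0:\ v'(p+)=1\}\in[0,\infty].
$$
Slopes are always real numbers, so the condition $|p|\le p_c$ is no restriction if $p_c=\infty$.

\subsection{Stationary distributions and convergence.}

\begin{thm}\label{th-main}
(i) For each $|p|\le p_c$ there is exactly one stationary distribution $\nu_p$ of slope $p$, and it is ergodic under translations. There is none of slope $p$ if $|p|>p_c$. Every translation-invariant stationary distribution with $\E|\eta_0|<\infty$ is a mixture of the $\nu_p$.

(ii) Let $\eta(0)$ have slope $p$, where $|p|\le p_c$. Let $\xi(0)$ be independent of it with distribution $\nu_p$, and let both processes use the same clocks. Then
$$
\E|\eta_0(t)-\xi_0(t)|\to0,\quad t\to\infty.
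$$
In particular, $\eta(t)$ converges in distribution to $\nu_p$, and the flat surface converges to $\nu_0$.

(iii) We have $p_c>0$. So there is a continuum of mutually singular stationary distributions.
\end{thm}

\subsection{Properties of the speed.}

\begin{thm}\label{th-convex}
If there are stationary distributions of slopes $p_1<p_2$, then
$$
v\Big(\frac{p_1+p_2}{2}\Big)<\frac{v(p_1)+v(p_2)}{2}.
$$
\end{thm}

\begin{thm}\label{th-pc}
We have $v'(0+)<1$, that is, $p_c>0$.
\end{thm}

The concave conjugate $g(\theta)=\inf_p[v(p)+p\theta]$ is the {\em shape function}. It describes the macroscopic profile of the cluster grown from one site, although we will not need this interpretation.

\begin{cor}\label{cor-shape}
The speed $v$ is strictly convex on $\{|p|\le p_c\}$, and $g$ is differentiable on $(-1,1)$.
\end{cor}

\section{The growth speed}
\label{sec-speed}

\subsection{Crude bounds on paths.}

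\begin{lem}\label{lem-crude}
Fix a space-time point, and consider the paths of duration $t$ that start at this point.

(i) The largest value of $\Delta$, and the largest value of $-\Delta$, are Poisson with mean $t$.

(ii) For each integer $k\ge1$, the probability that one of these paths has $w+|\Delta|\ge k$ is at most $(3t)^k/k!$.

(iii) With probability at least $1-Ce^{-t/C}$, every site within distance $t/2$ of the point is joined to it by one of these paths that moves in one direction only.

The same holds for the paths that end at the point.
\end{lem}

{\em Proof.} An extreme path always uses the next available ring, or the previous one if the endpoint is fixed. Its holding times are independent unit exponentials, which gives (i). For (iii), follow an extreme path as far as the desired site and stay there. A path as in (ii) yields $k$ rings at increasing times, each within distance one of the preceding ring. The expected number of such chains attached to the point is at most $(3t)^k/k!$. $\Box$

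Thus \eqref{eq-paths} involves finitely many initial sites, determined by the clocks alone. So the process is well defined for every initial state, and it is Feller in the product topology.

\subsection{Concentration.}

\begin{lem}\label{lem-conc}
For each $p$ there is $v(p)\in(0,\infty)$ such that $|G_p(t)-v(p)t|\le t^\alpha$ w.o.p., and $G_p(t)/t\to v(p)$ in $L_1$. The function $v$ is even, convex and $1$-Lipschitz.
\end{lem}

{\em Proof.} Let $H(t)$ be the height process started from $0$ at the origin and $-\infty$ elsewhere. Then $G_p(t)=\max_x[H(t,x)-px]$. This is non-decreasing in $t$, with jumps at most $\kappa=1+|p|$. For $k>0$ let $T_k$ be the first time when $G_p\ge k$, and let $m(k)=\E T_k$. The path that stays at the origin shows that $m(k)\le k+1$, and that $T_k\le2k$ w.o.p.

Let $u(H)$ be the expected time to reach level $k$ from a state $H$. It is non-increasing in $H$. Let $H^x$ be the result of a ring at $x$. Starting from $H$, the state just after the first ring at $x$ is at least $H^x$. Hence $0\le u(H)-u(H^x)\le1$. First-step analysis gives $\sum_x[u(H)-u(H^x)]=1$ until the level is reached. So the martingale $M_t=t\wedge T_k+u(H(t))$ has jumps bounded by $1$, and $\langle M\rangle_t\le t$. Freedman's inequality at time $2k$ gives
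\begin{equation}\label{eq-Tk}
|T_k-m(k)|\le k^{0.505}\quad\mbox{w.o.p.}
\end{equation}

Restarting from a maximizing site at time $T_k$ shows that $m$ is subadditive. So $m(k)/k$ converges to its infimum, which we call $1/v(p)$. It is positive by Lemma~\ref{lem-crude}(ii).

For a bound in the other direction, consider a path that reaches level $2k+\kappa$. It must gain at least $k$ after time $T_k$, and w.o.p. it is in $[-3k,3k]$ at that time. Apply the strong Markov property, and \eqref{eq-Tk} at each of these sites. We get $m(2k+\kappa)\ge2m(k)-Ck^{0.505}$ for $k\ge1$. By subadditivity, $m(2k)\ge2m(k)-Ck^{0.505}$. Iterating this,
$$
k/v(p)\le m(k)\le k/v(p)+Ck^{0.505}.
$$
Together with \eqref{eq-Tk}, this gives the concentration of $G_p(t)$. Convergence in $L_1$ follows from Lemma~\ref{lem-crude}(ii). Finally, $G_p(t)$ is convex in $p$, reflection exchanges $p$ and $-p$, and Lemma~\ref{lem-crude}(i) gives the Lipschitz bound. $\Box$

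\subsection{The speed of a surface of given slope.}

\begin{lem}\label{lem-speed}
Suppose $\eta(0)$ has slope $p$. Then $\eta(t)$ has slope $p$ for all $t$, and
$$
\E[h(t,0)-h(0,0)]=\int_0^t\E J_0(s)\,ds\le v(p)t+o(t).
$$
If the process is also stationary, then $\E J_0=v(p)$.
\end{lem}

{\em Proof.} Let $O_t(n)$ be the quantity \eqref{eq-osc} for $h(t,\cdot)$. Let $R$ be the largest $|\Delta|$ among paths on $[0,t]$ that end at $0$. By \eqref{eq-paths}, $h(t,0)-h(0,0)$ is at most $O_0(R)$ plus the maximum of $w-p\Delta$ over these paths. Since $R$ is independent of $h(0,\cdot)$, we have $\E O_0(R)=o(t)$. By Lemma~\ref{lem-conc} and a union bound over starting sites in $[-2t,2t]$, the maximum is at most $v(p)t+t^\alpha$ w.o.p. Its $L_2$ norm is $O(t)$ by Lemma~\ref{lem-crude}. This proves the inequality.

It also shows that $h(t,x)-h(0,x)$, which is a stationary sequence in $x$, has finite mean. So it is $o(|x|)$ a.s., and the slope is preserved.

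In the stationary case, use a maximizing path for $G_p(t)$. W.o.p. it ends in $[-2t,2t]$, and then $h(t,0)-h(0,0)\ge G_p(t)-O_t(2t)$. The left side is always non-negative, and $\E O_t(2t)=o(t)$ by stationarity. Hence $\E J_0\ge v(p)$. $\Box$

\section{Proof of Theorem~\ref{th-convex}}
\label{sec-convex}

\subsection{Setup and informal intuition.}

Let $\bar p=(p_1+p_2)/2$ and $\delta=(p_2-p_1)/2$. Let $\lambda(\cdot)$ be the affine function that agrees with $v$ at $p_1$ and $p_2$, and denote its slope by $-c$. By reflection we may assume $0\le c\le1$. We must show that $v(\bar p)<\lambda(\bar p)$.

For a path $\gamma$ on $[s,t]$ put
$$
z(\gamma)=\Delta(\gamma)-c(t-s),\qquad S_p(\gamma)=w(\gamma)-p\Delta(\gamma)-\lambda(p)(t-s).
$$
The {\em width} of $\gamma$ is $\sup_r|\gamma(r)-\gamma(s)-c(r-s)|$. Write $S=S_{\bar p}$. Since $S_p=S-(p-\bar p)z$,
\begin{equation}\label{eq-Shat}
\hat S:=\max_iS_{p_i}=S+\delta|z|,\qquad \min_iS_{p_i}=S-\delta|z|.
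\end{equation}

Let $U$ be a large integer, and think of lanes of width $U$ running at velocity $c$. Distinct lanes are independent, while a stationary surface is almost linear across many lanes. If one lane had a fair chance of offering $\hat S$ of order $U$, the surface would therefore grow too fast. So such gains are rare. By \eqref{eq-Shat}, a path then loses about $\delta U$ each time it changes lanes. We choose a time scale $\tau$ on which staying in a lane also costs a multiple of $U$, while gains are still rare. On this scale every option loses, so $S$ has a negative growth rate.

\subsection{Gains within a lane are rare.}

\begin{lem}\label{lem-lane}
Fix $a>0$ and an integer $K\ge1$. Consider the probability that some path on $[0,T]$, starting in $[-KU,KU]$ and of width at most $KU$, has $\hat S\ge aU$. It tends to $0$ as $U\to\infty$, uniformly in $T$.
\end{lem}

{\em Proof.} It suffices to treat $K=1$, with $S_p$ in place of $\hat S$ for one $p\in\{p_1,p_2\}$. Suppose the probability is at least $q>0$ for arbitrarily large $U$, with some $T=T(U)$.

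Let $h$ be stationary with slope $p$. Put $x_t=\lfloor ct\rfloor$, and let $O_t(n)$ be the quantity \eqref{eq-osc} for $h(t,x_t+\cdot)$. Its distribution does not depend on $t$. By Lemma~\ref{lem-speed},
$$
X=h(T,x_T)-h(0,0)-px_T-v(p)T
$$
has mean zero.

For $j\ge1$, let $A_j$ be the event in question, translated by $20jU$ in space. The corresponding path $\gamma$ satisfies $|\gamma(r)-cr-20jU|\le2U$ for all $r$. So the $A_j$ depend on disjoint sets of rings and are independent. On $A_j$ we have $h(T,\gamma(T))\ge h(0,\gamma(0))+w(\gamma)$, and hence
\begin{equation}\label{eq-X1}
X\ge aU-O_0(25jU)-O_T(25jU).
\end{equation}

We also need a cruder bound that does not involve $O_T$. Put $m_j=20jU/(c+1/4)$, which lies in $[16jU,80jU]$. If $m_j>T$, let $B_j$ be the sure event. Otherwise, let $B_j$ be the event that the following holds for every site $y$ with $|y-x_T|\le m_j/2$: some path joins $(T-m_j,y)$ to $(T,x_T)$, and all paths on $[T-m_j,T]$ starting at $y$ have score at most $9m_j$. By Lemma~\ref{lem-crude}, $\pr\{B_j^c\}\le Ce^{-j/C}$. We claim that on $A_j\cap B_j$,
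\begin{equation}\label{eq-X2}
X\ge-O_0(80jU)-CjU.
\end{equation}
If $m_j>T$, this follows from $h(T,x_T)\ge h(0,x_T)$. Otherwise $|\gamma(T-m_j)-x_T|\le m_j/4+3U\le m_j/2$. So we can follow $\gamma$ until time $T-m_j$ and then go to $(T,x_T)$. This gives $h(T,x_T)\ge h(0,\gamma(0))+w(\gamma)-9m_j$. Now \eqref{eq-X2} follows from $S_p(\gamma)\ge0$.

Let $N$ be the first $j$ for which $A_j\cap B_j$ occurs. Then
$$
\pr\{N>2k\}\le(1-q)^k+\sum_{j>k}Ce^{-j/C},
$$
and $N$ is independent of $h(0,\cdot)$. Use \eqref{eq-X1} when $N\le k$ and \eqref{eq-X2} when $N>k$. We obtain
$$
0=\E X\ge aU\,\pr\{N\le k\}-2\E O_0(25kU)-CU\,\E[N;N>k].
$$
Choose $k$ large, depending on $a$ and $q$, and then $U$ large. By \eqref{eq-osc} the right side is positive, a contradiction. $\Box$

\subsection{Choice of the time scale.}

Fix $\epsilon=\delta/100$ and $q=e^{-40}$. For an integer $t\ge0$, let $\pi(t)$ be the probability that some path on $[0,t]$, starting in $[-U,U]$ and of width at most $U$, has $S\ge-\epsilon U$. Let $\tau=\tau(U)\le\infty$ be the first integer with $\pi(\tau)<q$. Note that $\pi(0)=1$.

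\begin{lem}\label{lem-wait}
There is $q'>0$ such that the following holds for all large $U$, all integers $r\le\tau$, and every space-time point. With probability at least $q'$, some path of duration $r$ starts at this point, has width at most $2U$, and satisfies $\min_iS_{p_i}\ge-4\epsilon U$. The same holds for paths that end at the point.
\end{lem}

{\em Proof.} Let $n=\lfloor\epsilon'U\rfloor$. Choose $\epsilon'>0$ so small that any path of duration at most $2n$, staying within distance $n$ of its start, has width at most $U$ and $\min_iS_{p_i}\ge-\epsilon U$. If $r\le2n$, stay at one site.

Otherwise $t=r-2n<\tau$, so $\pi(t)\ge q$. By Lemma~\ref{lem-lane}, with probability at least $q/2$ there is a path as in the definition of $\pi(t)$ that also has $\hat S\le\epsilon U$. For this path, $\min_iS_{p_i}=2S-\hat S\ge-3\epsilon U$.

Its possible starting sites are covered by at most $C/\epsilon'$ intervals of $n$ sites. So, for one deterministic interval, such a path starts in that interval with probability at least $q\epsilon'/C$. Translate this event so that the interval lies within distance $n$ of the given site, and the path starts $2n$ time units after the given time. By Lemma~\ref{lem-crude}(iii), the given point is joined to all sites of the interval with probability at least $1/2$. The two events use disjoint time intervals, so they are independent. Concatenation gives the required path.

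For paths that end at the point, argue in the same way with the endpoint, which lies within $2U$ of $ct$. $\Box$

Call a path {\em profitable} if it has width at most $U$ and $\hat S\ge10\epsilon U$. Let $\beta(T)$ be the probability that there is a profitable path on some $[s,t]\subseteq[0,T]$ with $|\gamma(s)-cs|\le U+1$.

\begin{lem}\label{lem-profit}
For large $U$ we have $\tau<\infty$. Moreover, $\beta(\tau)\to0$ as $U\to\infty$.
\end{lem}

{\em Proof.} Let $T\le\tau$ be an integer. A path counted in $\beta(T)$ can be extended to integer starting and ending times by staying in place. For large $U$, the extended path on $[s,t]$ satisfies
$$
|\gamma(s)-cs|\le2U,\qquad \mbox{width}\le2U,\qquad \hat S\ge9\epsilon U.
$$
Take the first integer $t$ at which a path with these properties ends, and select one using the rings up to time $t$. The later rings are independent of this selection. By Lemma~\ref{lem-wait}, the path extends to time $T$ with conditional probability at least $q'$. So, with probability at least $q'\beta(T)$, there is an integer $s$ and a path on $[s,T]$ with
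$$
|\gamma(s)-cs|\le2U,\qquad \mbox{width}\le4U,\qquad \hat S\ge5\epsilon U.
$$
Now take the last such integer $s$, and select a path using the rings after time $s$. The earlier rings are independent of this selection, so Lemma~\ref{lem-wait} extends the path back to time $0$.

Thus, with probability at least $(q')^2\beta(T)$, some path on $[0,T]$ starts in $[-4U,4U]$, has width at most $6U$, and has $\hat S\ge\epsilon U$. By Lemma~\ref{lem-lane}, $\sup_{T\le\tau}\beta(T)\to0$ as $U\to\infty$.

For fixed $U$, however, $\beta(T)\to1$ as $T\to\infty$. Indeed, staying at $\lfloor ck\rfloor$ during $[k,k+1]$ is profitable if that site rings often enough, and these events are independent in $k$. Hence $\tau<\infty$ for large $U$. $\Box$

\subsection{Completion of the proof.}

Say that site $x$ is in {\em cell} $\lfloor(x-cr)/U\rfloor$ at time $r$. Fix a time slab $[k\tau,(k+1)\tau]$ and a starting cell. Let $Y_j$ be the largest $S$ among paths that cross the slab from this cell and end $j$ cells to its right, where $j\in\Z$. Put $Y_j=-\infty$ if there are none. We claim that for large $U$,
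\begin{equation}\label{eq-slab}
\sum_j\E\exp\big(3Y_j/(\epsilon U)\big)\le1/2.
\end{equation}

Cut a path into successive pieces. A piece is completed as soon as it has $|z|\ge U-1$ or $\hat S\ge10\epsilon U$. There are finitely many complete pieces, followed by one incomplete piece. Jumps of $z$ are at most $1$, so every piece has width at most $U$ and changes the cell by at most one. Jumps of $\hat S$ are bounded. So for large $U$ there are three kinds of pieces:
\begin{itemize}
\item profitable complete pieces, with $S\le11\epsilon U$;
\item other complete pieces, with $S=\hat S-\delta|z|\le10\epsilon U-\delta(U-1)\le-50\epsilon U$;
\item the incomplete piece, with $S\le10\epsilon U$.
\end{itemize}

The {\em itinerary} of the path lists the kind and the cell change of each piece. Fix an itinerary with $b$ profitable pieces. It prescribes the cell in which each of them starts. For each in turn, wait for the earliest completion of a profitable path that starts in the prescribed cell after the previous completion. By the strong Markov property and translation invariance, the itinerary is realized with probability at most $\beta(\tau)^b$.

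A path with no complete piece is, up to translation, one of those considered in the definition of $\pi(\tau)$. So all such paths have $S<-\epsilon U$, except on an event of probability less than $q$.

Summing over itineraries with $m$ complete pieces, and then over $m$, bounds the left side of \eqref{eq-slab} by
$$
3\big(e^{-3}+qe^{30}\big)+3e^{30}\sum_{m\ge1}\big(3e^{-150}+3\beta(\tau)e^{33}\big)^m .
$$
By Lemma~\ref{lem-profit}, this is less than $1/2$ for large $U$. This proves \eqref{eq-slab}.

Fix such a $U$. Different slabs are independent. Summing over the cells visited at times $\tau,2\tau,\dots,k\tau$, we get
$$
\E\exp\Big(\frac{3}{\epsilon U}\big[G_{\bar p}(k\tau)-\lambda(\bar p)k\tau\big]\Big)\le2^{-k}.
$$
By Jensen's inequality, $v(\bar p)\le\lambda(\bar p)-\epsilon U\log2/(3\tau)<\lambda(\bar p)$. $\Box$

\section{Existence of stationary distributions}
\label{sec-exist}

\subsection{Decomposition by slope.}
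\label{sec-decomp}

Let $\mu$ be stationary and translation invariant, with $\E|\eta_0|<\infty$. By the ergodic theorem, $\rho=\lim_{|x|\to\infty}h(x)/x$ exists a.s., and $\E\rho=\E\eta_0$. For almost every value of $\rho$, the conditional distribution given $\rho$ has slope $\rho$. By Lemma~\ref{lem-speed}, $\rho$ is conserved in time. So almost all these conditional distributions are stationary: check this for rational times and cylinder sets, and use continuity in time. Lemma~\ref{lem-speed} then gives
\begin{equation}\label{eq-mix}
\E_\mu J_0=\E_\mu v(\rho).
\end{equation}

\subsection{Limits of time averages.}

\begin{lem}\label{lem-limit}
Let $\eta(0)$ have slope $p$, where $|p|\le p_c$. Let $\mu_t$ be the distribution of $\eta(s)$, averaged over $s\in[0,t]$. The family $\{\mu_t,\ t\ge1\}$ is tight. If $\mu_{t_n}\to\mu$ with $t_n\to\infty$, then $\mu$ is stationary and has slope $p$, and $|\eta_0|$ is uniformly integrable under the $\mu_{t_n}$.
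\end{lem}

{\em Proof.} We may assume $p\ge0$. We have $J_0\ge\eta_0^+$ and $J_0\ge\eta_{-1}^-$, so Lemma~\ref{lem-speed} bounds $\E_{\mu_t}|\eta_0|$. This gives tightness. The limit $\mu$ is translation invariant, has $\E_\mu|\eta_0|<\infty$, and is stationary by the Feller property.

Pass to any subsequence along which $\E_{\mu_{t_n}}\eta_0^\pm\to\E_\mu\eta_0^\pm+m_\pm$. Here $m_\pm\ge0$, and
\begin{equation}\label{eq-mass}
p=\E_\mu\rho+m_+-m_-.
\end{equation}
Apply Fatou's lemma to $J_0-\eta_0^+$ and to $J_0-\eta_{-1}^-$, and use Lemma~\ref{lem-speed} and \eqref{eq-mix}. For any subgradient $\sigma$ of $v$ at $p$ we obtain
$$
v(p)\ \ge\ \E_\mu v(\rho)+\max(m_+,m_-)\ \ge\ v(p)-\sigma(m_+-m_-)+\max(m_+,m_-)\ \ge\ v(p).
$$
So equality holds throughout:
$$
v(\rho)=v(p)+\sigma(\rho-p)\ \mbox{ a.s.},\qquad \max(m_+,m_-)=\sigma(m_+-m_-).
$$
If $p<p_c$ or $p=0$, we can take $|\sigma|<1$, and then $m_\pm=0$. If $p=p_c>0$, take $\sigma=1$. Then $m_-=0$ and $\rho\ge p_c$ a.s., so \eqref{eq-mass} gives $m_+=0$. In both cases $m_\pm=0$. This proves uniform integrability, and also $\E_\mu\rho=p$.

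If $\rho$ were not a.s. constant, there would be stationary distributions with two different slopes between which $v$ is affine. This contradicts Theorem~\ref{th-convex}. Hence $\rho=p$ a.s. $\Box$

\section{Proof of Theorem~\ref{th-pc}}
\label{sec-pc}

Suppose $p_c=0$. Then $v(p)=V+|p|$ for all $p$, where $V=v(0)$. By Lemma~\ref{lem-limit} there is a stationary process $h$ of slope $0$. The {\em deficiency} of a path on $[s,t]$ is
$$
\dfc(\gamma)=h(t,\gamma(t))-h(s,\gamma(s))-w(\gamma).
$$
It is non-negative, and it adds up under concatenation.

\subsection{Informal intuition for the proof.}

The identity $v(p)=V+|p|$ means that paths moving at the largest possible velocity, in either direction, score at the optimal rate. Two such paths cross. This produces a near tie between routes from the left and routes from the right. But a path of maximal velocity stays in a thin tube, and the best score in a thin tube fluctuates too much for near ties to be likely.

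\subsection{Fast paths with small deficiency.}

\begin{lem}\label{lem-fast}
Let $L\to\infty$ through even integers. With probability tending to one, there are paths $\gamma_-$ and $\gamma_+$ on $[0,L]$ such that
$$
\dfc(\gamma_\pm)\le L^{0.15},\qquad |\gamma_\pm(0)\mp L/2|\le L^{0.95},\qquad \sup_r|\gamma_\pm(r)-\gamma_\pm(0)\pm r|\le2L^{0.55}.
$$
\end{lem}

{\em Proof.} We construct $\gamma_-$; the construction of $\gamma_+$ is the mirror image. Let $m=\lceil L^{0.8}\rceil$ and $T=mL$, so that $T^\alpha\le CL^{0.918}$. Let $\mathcal G$ be the event that:
\begin{itemize}
\item $G_{-1}(T)\ge(V+1)T-T^\alpha$ and $G_0(T)\le VT+T^\alpha$;
\item every path on any $[s,t]\subseteq[0,T]$, starting in $[-2T,2T]$, has $|\Delta|\le t-s+T^\alpha$, and has $|\Delta|\le t-s+L^\alpha$ if $t-s\le L$.
\end{itemize}
This event depends on the clocks only. It holds w.o.p., by Lemmas~\ref{lem-crude}(i) and \ref{lem-conc} and a union bound over sites and integer times.

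Let $\gamma$ be a maximizing path for $G_{-1}(T)$, that is, for $w+\Delta$. On $\mathcal G$,
$$
\Delta(\gamma)\ge T-2T^\alpha,\qquad w(\gamma)\ge VT-2T^\alpha,\qquad \sup_t|\gamma(t)-t|\le3T^\alpha .
$$
Put $X=h(T,T)-h(0,0)-VT$, which has mean zero. Put $Q=\sum_{|x-T|\le3T^\alpha+1}|\eta_x(T)|$, so that $\E Q\le CT^\alpha$. On $\mathcal G$,
$$
0\le\dfc(\gamma)\le X+Q+2T^\alpha .
$$
Off $\mathcal G$ we use $X\ge h(0,T)-h(0,0)-VT$. The right side is independent of $\mathcal G$ and has $L_1$ norm $O(T)$. It follows that $\E X^+=\E X^-\le CT^\alpha$. Therefore $\E[\dfc(\gamma);\mathcal G]\le CT^\alpha$.

Divide $[0,T]$ into $m$ windows of length $L$. Let $d_k$ and $\Delta_k$ be the deficiency and the displacement of $\gamma$ in window $k$. Averaged over $k$, $\E[d_k;\mathcal G]$ is at most $CL^{0.118}$. On $\mathcal G$, the numbers $L+L^\alpha-\Delta_k$ are non-negative, and their average is at most $2L^\alpha$.

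By Markov's inequality there is a deterministic window $k$ in which, with probability tending to one, $d_k\le L^{0.15}$ and $\Delta_k\ge L-L^{0.55}$. The displacement over the first $r$ time units of this window is at most $r+L^\alpha$. It is also at least $\Delta_k-(L-r)-L^\alpha\ge r-2L^{0.55}$. Translate the window in time and space, using stationarity. $\Box$

\subsection{A near tie.}

Let $b=\lceil L^{0.6}\rceil$. For $j$ with $-0.6L\le jb\le-0.4L$, define the tube
$$
\Lambda_j=\{(r,x)\in[0,L/4]\times\Z:\ |x-r-jb|\le b\}.
$$
For large $L$, all tubes lie in $\{x<0\}$. Consider paths on $[0,L]$ that end at site $0$, and give each the value $h(0,\gamma(0))+w(\gamma)$. Let $A_j$ be the largest value among those that stay in $\Lambda_j$ during $[0,L/4]$. Let $B$ be the largest value among those that stay in $\{x>0\}$ during $[0,L/4]$. An empty maximum is $-\infty$.

We claim that, with probability tending to one, $B$ is finite and
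\begin{equation}\label{eq-tie}
\big|\max_jA_j-B\big|\le2L^{0.15}.
\end{equation}
Two paths cannot exchange their order without sharing a site. So the paths of Lemma~\ref{lem-fast} meet, at a time $r^*=L/2+o(L)$. By \eqref{eq-paths}, some path $\gamma_0$ on $[0,L]$ ends at $0$ and has deficiency zero. Since $\gamma_+(L)<0<\gamma_-(L)$, the path $\gamma_0$ meets one of $\gamma_\pm$ at a time $r'\ge r^*$.

Start along either $\gamma_-$ or $\gamma_+$, and follow it until $r^*$. Then follow the path that meets $\gamma_0$ until $r'$, and finish along $\gamma_0$. Both resulting paths have deficiency at most $2L^{0.15}$. During $[0,L/4]$, the first stays in one tube and the second stays in $\{x>0\}$. So $\max_jA_j$ and $B$ both lie in $[h(L,0)-2L^{0.15},h(L,0)]$. This proves \eqref{eq-tie}.

\subsection{Near ties are unlikely.}

Tubes whose indices are congruent modulo $3$ are disjoint. Fix one residue class, and condition on $h(0,\cdot)$ and on all rings outside the tubes of this class. Then $B$ is fixed. The $A_j$ of this class are independent, each being a function of the rings in its own tube.

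Fix an integer $y$, and let $r_j$ be the conditional probability that $A_j>y$. Adding a ring never decreases $A_j$. Adding it on a maximizing path increases $A_j$ by at least one, and the part of that path in $\Lambda_j$ has measure $L/4$. Apply \eqref{eq-mecke} with $F=\bI\{A_j>y\}$. Since $|\Lambda_j|\le CL^{1.6}$, the number of rings in $\Lambda_j$ is w.o.p. within $L^{0.81}$ of its mean. So, for large $L$ and uniformly in the conditioning,
$$
(L/4)\,\pr\{A_j=y\}\le L^{0.81}r_j+L^{-10}.
$$
With sums, products and maxima taken over the residue class,
$$
\pr\{\max_jA_j=y\}\le\sum_j\pr\{A_j=y\}\prod_{i\ne j}(1-r_i)\le4L^{-0.19}\sum_jr_j\prod_{i\ne j}(1-r_i)+L^{-9}.
$$
The last sum is the probability that exactly one $A_j$ exceeds $y$, so it is at most $1$.

Now sum over the integers $y$ within $2L^{0.15}$ of $B$, and over the three classes. We find that \eqref{eq-tie} has probability $O(L^{-0.04})$. This contradicts the previous subsection, so $p_c>0$. $\Box$

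\section{Proof of Theorem~\ref{th-main}}
\label{sec-main}

\subsection{The $L_1$ contraction.}

Let $h$ and $h'$ use the same clocks. Put $D=h'-h$ and $\zeta=\eta'-\eta$, so that $\zeta_x=D(x+1)-D(x)$. Rule \eqref{eq-rule} is monotone and commutes with adding a constant. So after a ring at $x$, the new value of $D(x)$ lies between the smallest and the largest of $D(x-1)$, $D(x)$ and $D(x+1)$. The function $y\mapsto|y-D(x-1)|+|D(x+1)-y|$ is convex, and among these three points it is largest at $D(x)$. Hence the ring does not increase $|\zeta_{x-1}|+|\zeta_x|$.

Let $\Gamma\ge0$ be the decrease in this sum caused by a ring at $x=0$. It is an integer-valued local function of $(\eta,\eta')$. If the initial joint distribution is translation invariant and both marginals have a slope, then
\begin{equation}\label{eq-contr}
\E|\zeta_0(t)|+\int_0^t\E\Gamma(s)\,ds=\E|\zeta_0(0)|.
\end{equation}

\begin{lem}\label{lem-order}
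Suppose the joint distribution of $(\eta,\eta')$ is stationary and translation invariant, and $\E\Gamma=0$. Then a.s. either $\zeta_x\ge0$ for all $x$, or $\zeta_x\le0$ for all $x$.
\end{lem}

{\em Proof.} Since $\E\Gamma=0$, a.s. no ring strictly decreases the total variation of $D$.

Suppose that $\zeta_a,\dots,\zeta_{b-1}$ has at least two sign changes. With positive probability, the rings at sites $a,\dots,b$ during $[0,1]$ are exactly the following: first $k$ rings at $a+1$, and then one ring at each of $a+2,\dots,b-1$, in this order. If $k$ is large, both $h$ and $h'$ copy their height at $a+1$ to all these sites. Then $D$ equals a constant $d$ on $[a+1,b-1]$, and $d$ lies in the original range of $D$ on $[a,b]$.

The new total variation on $[a,b]$ is $|D(a)-d|+|d-D(b)|$. The linear interpolation of the old $D$ takes the value $d$ somewhere. Because of the two sign changes, it fails to be monotone on at least one side of that point. So the old total variation was strictly larger, a contradiction.

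Thus $\zeta$ a.s. changes sign at most once. By translation invariance, any sign that occurs does so infinitely often in both directions. So the two signs cannot both occur. $\Box$

\subsection{Completion of the proof of Theorem~\ref{th-main}.}

Let $|p|\le p_c$, and let $\eta(0)$ and $\eta'(0)$ be independent, both of slope $p$. By Lemma~\ref{lem-limit}, the time-averaged joint distributions converge along some $t_n\to\infty$. The limit is stationary and translation invariant, and both its marginals have slope $p$. By \eqref{eq-contr} and Fatou's lemma, it has $\E\Gamma=0$.

By Lemma~\ref{lem-order}, under the limit $\zeta$ has a single sign. Its spatial average is $p-p=0$, so $\zeta=0$ a.s. The uniform integrability in Lemma~\ref{lem-limit} now gives
$$
\frac1{t_n}\int_0^{t_n}\E|\zeta_0(s)|\,ds\to0.
$$
By \eqref{eq-contr}, $\E|\zeta_0(t)|$ is non-increasing. Hence $\E|\zeta_0(t)|\to0$.

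Lemma~\ref{lem-limit}, applied to i.i.d. differences with mean $p$, gives a stationary distribution $\nu_p$ of slope $p$. The convergence just proved shows that it is unique, and it proves (ii).

To see that $\nu_p$ is ergodic, apply (ii) with i.i.d. initial differences. Then $\eta(t)$ is ergodic for each $t$, being a factor of an i.i.d. field. For a bounded local function $f$, the limiting spatial averages of $f$ over $\xi(t)$ and over $\eta(t)$ differ in $L_1$ by at most $C\pr\{\eta_0(t)\ne\xi_0(t)\}$, which tends to $0$. The second average is constant, and the distribution of the first does not depend on $t$. So the first is constant too.

If $p>p_c$, then $v$ is affine on $[p_c,p]$, and $\nu_{p_c}$ exists. By Theorem~\ref{th-convex} there is no stationary distribution of slope $p$. The case $p<-p_c$ is symmetric. The statement about mixtures follows from Section~\ref{sec-decomp}. This proves (i). Part (iii) is Theorem~\ref{th-pc}. $\Box$

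\smallskip
{\em Proof of Corollary~\ref{cor-shape}.} Strict convexity follows from Theorems~\ref{th-main}(i) and \ref{th-convex}. Let $|\theta|<1$. The extreme paths of Lemma~\ref{lem-crude}(i) show that $v(p)\ge|p|$, so $v(p)+p\theta$ attains its minimum. Every minimizer satisfies $|p|\le p_c$, so the minimizer is unique. Hence $g$ is differentiable at $\theta$. $\Box$

\section{Discussion}
\label{sec-discuss}

The results give the translation-invariant equilibrium picture of one-dimensional ballistic deposition in terms of a single number $p_c$. We do not know whether $p_c$ is finite. If it is, no equilibrium has a larger slope, which would correspond to the excess slope condensing into cliffs. Our proof of convergence gives no rate. We have also not considered stationary distributions that are not translation invariant, or that have non-integrable height differences.

Chatterjee's conjecture was made in all dimensions, and we have settled it only in dimension one. The lanes in Section~\ref{sec-convex}, the crossing of paths in Section~\ref{sec-pc}, and the contraction in Section~\ref{sec-main} all use the order of the line. Higher dimensions will need other arguments.

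\end{document}
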